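\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\BB}{\mathcal B}
\newcommand{\Dir}{\mathrm D}
\newcommand{\Neu}{\mathrm N}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\LSP}{LSP}
\DeclareMathOperator{\Sil}{Sil}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

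\title{Totally Silent Orbits and the Entropy of Silent Lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The length of a periodic billiard orbit is silent if the wave trace is $C^\infty$ near it. Koval and Vig obtained any finite order of smoothness at one length, for deformations of ellipses. We determine which infinite discrete sets can be silenced. A locally finite set consists, up to finitely many points, of silent lengths for a dense set of smooth strictly convex planar domains if and only if its entropy, defined by covering numbers, is zero. On such a set, all Dirichlet and Neumann wave invariants can be prescribed at once. In particular, a dense set of domains have a periodic orbit which is silent together with all of its iterates. The construction produces orbits of prescribed lengths near a heteroclinic cycle coming from the string construction. The converse uses Yomdin's quantitative Sard theorem.
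\end{abstract}

\maketitle

\section{Main results}

On a circle, the distribution $\sum_k\cos t\lambda_k$ formed from the eigenfrequencies is singular at the length of every closed geodesic. We study how badly this can fail for a convex drum. Let $\DD$ be the space of bounded planar domains with smooth boundary of positive curvature, with the $C^\infty$ topology. For $\Omega\in\DD$ and $\bullet\in\{\Dir,\Neu\}$, let
\[
w^\bullet_\Omega(t)=\sum_k\cos t\lambda_k ,
\]
where the $\lambda_k^2$ are the Dirichlet or Neumann eigenvalues. Write $\ell=|\pa\Omega|$ and $\N=\{1,2,\dots\}$. The length spectrum $\LSP(\Omega)$ is the closed set formed by $\ell\N$ and the lengths of all periodic billiard orbits, iterates included. The Poisson relation \cite{AM,PS} says that $w_\Omega^\bullet$ is smooth on $(0,\infty)\setminus\LSP(\Omega)$. Its defect is the set of \textbf{silent lengths},
\[
\Sil(\Omega)=\LSP(\Omega)\setminus\operatorname{SingSupp}w^\Dir_\Omega .
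\]

Koval and Vig \cite{KV} proved that for each finite $m$, every ellipse has small deformations whose wave trace is $C^m$ near one point of the length spectrum. We obtain $C^\infty$ cancellations, near every domain, on infinite sets of lengths given in advance, and we identify the sets for which this is possible.

For $\Lambda\subset(0,\infty)$, let $\NN_\Lambda(t)\geq1$ be the least number of closed intervals of length $e^{-t}$ needed to cover $\Lambda\cap[0,t]$. The \textbf{entropy} of $\Lambda$ is
\[
\ent\Lambda=\limsup_{t\to\infty}\frac{\log\NN_\Lambda(t)}{t}.
\]
We call $\Lambda$ locally finite if each $\Lambda\cap[0,t]$ is finite.

\begin{theo}\label{main}
For a locally finite set $\Lambda\subset(0,\infty)$, the following are equivalent.
\begin{enumerate}
\item $\ent\Lambda=0$.
\item The domains for which all but finitely many points of $\Lambda$ are silent lengths are dense in $\DD$.
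\item Every neighborhood of the unit disk contains such a domain.
\end{enumerate}
\end{theo}

For example, $\{\sqrt n\}$ and $\{(\log n)^2\}$ can be silenced in this sense, and $\{\log n\}$ cannot. Every set of subexponential growth has entropy zero. So do sets of arbitrarily fast growth: take $M_n$ points in $[n,n+e^{-M_n}]$ for each $n$.

An orbit whose length is silent might still be heard through its iterates. Call it \textbf{totally silent} if every multiple of its length is silent.

\begin{theo}\label{total}
For every nonempty open $U\subset\DD$ and every sufficiently large $L$, some $\Omega\in U$ has a totally silent primitive orbit of length $L$. In fact, both $w^\Dir_\Omega$ and $w^\Neu_\Omega$ are smooth near every nonzero rational multiple of $L$.
\end{theo}

\subsection{Wave invariants}
Suppose that $L\in\LSP(\Omega)\setminus\ell\N$ and that all orbits of length $L$ are nondegenerate. Let $\rho\in C_c^\infty(0,\infty)$ be real, equal to $1$ near $L$, and such that $\supp\rho\cap\LSP(\Omega)=\{L\}$. Then \cite{GM,PS}
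\begin{equation}\label{trace}
\int\rho(t)e^{i\lambda t}w^\bullet_\Omega(t)\,dt\sim e^{i\lambda L}\sum_{j\geq0}B_j^\bullet(L)\lambda^{-j},
\qquad B_j^\bullet(L)=\sum_{\operatorname{length}(\gamma)=L}B^\bullet_{\gamma,j},
\end{equation}
as $\lambda\to+\infty$. Since $w^\bullet_\Omega$ is real, it is smooth near $L$ exactly when all the wave invariants $B^\bullet_j(L)$ vanish. The theorems above follow from the next two.

\begin{theo}\label{prescribe}
Let $U\subset\DD$ be open and nonempty, and let $G\geq1$ be a nondecreasing function with $\log G(t)=o(t)$. There is $T_0$ with the following property. Let $\Lambda\subset[T_0,\infty)$ be locally finite with $\NN_\Lambda\leq G$, and let $\Lambda'\subset(0,\infty)$ be a countable set containing $\Lambda$. Let $\beta_j^\bullet(L)\in\C$ be arbitrary, for $L\in\Lambda$, $j\geq0$ and $\bullet\in\{\Dir,\Neu\}$. Then there is $\Omega\in U$ such that:
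\begin{enumerate}
\item every $L\in\Lambda$ is the length of a primitive orbit and is isolated in $\LSP(\Omega)$, and all orbits of length $L$ are nondegenerate;
\item $B_j^\bullet(L)=\beta_j^\bullet(L)$ for all $L\in\Lambda$, all $j$ and both boundary conditions;
\item $\Lambda'\cap\ell\N=\emptyset$, and every point of $\Lambda'\cap\LSP(\Omega)$ is an integer multiple of a point of $\Lambda$.
\end{enumerate}
\end{theo}

\begin{theo}\label{converse}
For every $\eta>0$, all domains in some neighborhood of the unit disk satisfy $\ent\Sil(\Omega)\leq\eta$.
\end{theo}

Indeed, Theorem \ref{prescribe} with $\beta_j^\bullet=0$ gives $(1)\Rightarrow(2)$ in Theorem \ref{main}, and Theorem \ref{converse} gives $(3)\Rightarrow(1)$. Theorem \ref{total} is the case $G(t)=t+1$, $\Lambda=L\N$, $\Lambda'=L\Q_{>0}$, $\beta_j^\bullet=0$.

\begin{rema}
The finite exceptional set in Theorem \ref{main} cannot be avoided, because the shortest length is locally bounded below on $\DD$. We do not assert that our domains have no silent lengths outside $\Lambda$. We also leave open the existence problem for sets with finite accumulation points.
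\end{rema}

\subsection{Outline of the proof}
The lengths in Theorem \ref{prescribe} are not ours to choose. Each of them must be attained exactly, and the infinitely many deformations which achieve this must be summable in $C^\infty$.

\smallskip\noindent\textbf{Step 1.} Deforming a caustic, we create two hyperbolic orbits joined by a curve of heteroclinic orbits in one direction and a transverse heteroclinic orbit in the other. Consider trajectories which run repeatedly around this cycle. Each visit to a certain arc adds to their length the height of the boundary at the point visited, up to an exponentially small error.

\smallskip\noindent\textbf{Step 2.} We put small bumps on this arc, whose heights serve as the digits of a number system. Visiting the right bumps approximates any large length with nearly exponential accuracy. Zero entropy leaves enough room on the arc to correct all the remaining errors. This gives degenerate orbits of every length in $\Lambda$, with all four Maslov phases and both parities of the number of reflections.

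\smallskip\noindent\textbf{Step 3.} We move these orbits into general position. All other orbits with lengths in $\Lambda'$, except iterates of the chosen ones, can then be removed without changing the jets of the boundary at the chosen vertices.

\smallskip\noindent\textbf{Step 4.} We change the jet at one vertex of each orbit. Since the orbits start out degenerate, an arbitrarily small change produces any desired wave invariants.

\subsection{Structure of the paper}
Section \ref{sec:back} discusses earlier work and Section \ref{sec:prel} collects the tools. Steps 1--4 occupy Sections \ref{sec:cycle}--\ref{sec:proof}, in that order. Section \ref{sec:conv} proves Theorem \ref{converse} and depends only on Section \ref{sec:prel}.

\section{Background}\label{sec:back}

\subsection{Trace formulae and cancellations}
The expansion \eqref{trace} is due to Guillemin and Melrose \cite{GM}. For generic domains, distinct primitive orbits have rationally independent lengths, so nothing can cancel \cite{PS}. The closest earlier work is \cite{KV}, which rests on the calculations in \cite{KKV} and leaves $C^\infty$ cancellation open. From \cite{KV} we take the words ``silent'' and ``stray'', and the idea of balancing nearly degenerate orbits with four Maslov phases. There the number of orbits grows with the order of smoothness. We use eight orbits per length, and exploit the linear dependence of each invariant on the highest derivative of the boundary that it contains. This dependence is the basis of Zelditch's inverse results \cite{Z1,Z2}. We derive the version we need from the variational formula of Hezari and Zelditch \cite{HZ}.

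In the other direction, Marvizi and Melrose \cite{MM} showed that extremal polygons with many sides are audible under a noncoincidence condition; see also \cite{Vi}. Zhou \cite{Zh} recently used Yomdin's theorem to show that few coincidences occur just below the perimeter. Theorem \ref{converse} combines the same two tools, with estimates that are uniform as the length grows.

\subsection{Dynamical methods}
That flat homoclinic tangencies generate very degenerate periodic orbits is an idea of Gonchenko, Turaev and Shilnikov \cite{GTS}, brought to billiards by Callis \cite{Ca}. Phase locking in the string construction was studied by Gutkin and Knill \cite{GK}. Our general position argument is a constrained version of those in \cite{PS}, and the staircases in Section \ref{sec:lengths} follow the construction of functions with prescribed critical values in \cite{BN}.

\section{Dynamical and microlocal preliminaries}\label{sec:prel}

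We describe nearby domains by their radial functions, which lie in a complete metric space. Infinitely many successive deformations therefore converge within a given open subset of $\DD$, provided that each can be taken arbitrarily small.

\subsection{The length functional}
Periodic orbits with $q$ reflections are the critical points of the perimeter $\LL$ of inscribed closed $q$-gons with distinct consecutive vertices. We identify orbits which differ by starting point or direction, and write $\pa\gamma$ for the set of vertices of $\gamma$. If $P_\gamma$ is the linearized Poincar\'e map, then $\det(I-P_\gamma)$ equals $\det\pa^2\LL$ times a nonzero factor which depends only on the polygon \cite{KT}. The orbit is nondegenerate if these determinants are nonzero.

Along any trajectory, the Hessian of length is tridiagonal with nonzero off-diagonal entries. The curvature at a vertex enters only the corresponding diagonal entry, affinely and with nonzero slope. Sequences annihilated by the Hessian are called Jacobi fields. We call a trajectory from $X$ to $Y$ \textbf{regular} if its intermediate vertices form a nondegenerate critical point of length with $X,Y$ fixed. Here $X,Y$ may lie slightly off the boundary. The \textbf{signature} of a regular trajectory is that of this Hessian. A \textbf{loop} is a trajectory with $X=Y$; it need not obey the reflection law at $X$.

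\subsection{Nearly glancing orbits}
Let $x\in\R/\Z$ be Lazutkin's parameter, whose derivative with respect to arclength is proportional to the power $2/3$ of the curvature. For small increments $\Delta_i=x_{i+1}-x_i$, the billiard map reads \cite{La}
\begin{equation}\label{laz}
x_{i+1}=x_i+\Delta_i,\qquad \Delta_{i+1}=\Delta_i+\Delta_i^4\,F(x_i,\Delta_i),
\end{equation}
with $F$ smooth. Taylor expansion at the midpoint shows that an arc exceeds its chord by $c_\Omega\Delta^3(1+O(\Delta^2))$, where $c_\Omega>0$ is constant.

\begin{lemm}\label{glancing}
Let $t$ be large. A periodic orbit of length $L\leq t$ with $q>t^4$ reflections has, when suitably oriented, winding number $1\le p=O(t)$, and
\begin{equation}\label{glan}
\Delta_i=\frac pq\bigl(1+O(t^3q^{-2})\bigr),\qquad L=p\ell-c_\Omega\frac{p^3}{q^2}\bigl(1+O(t^3q^{-2})\bigr).
\end{equation}
Two such orbits of equal length have the same $(p,q)$. For this $(p,q)$, each boundary point is the base of a unique loop with $q$ links, winding number $p$ and $\Delta_0\in[p/2q,2p/q]$. These loops are regular and form a smooth family. All constants are locally uniform in $\Omega$.
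\end{lemm}

\begin{proof}
Some link has length at most $t/q$, so we may assume $0<\Delta_0=O(t/q)$. By \eqref{laz}, the relative change of $\Delta_i$ in $q$ steps is $O(q\Delta_0^3)=O(t^3q^{-2})$. Since $\sum\Delta_i=p$, this gives \eqref{glan}. Equal lengths force first $p=p'$ and then $|q-q'|=O(t^3/\min(q,q'))<1$.

For $\Delta_0\in[p/2q,2p/q]$ we get in the same way $x_q-x_0=q\Delta_0(1+o(1))$. Denote derivatives in $\Delta_0$ by a dot. Then $\dot x_0=0$, $\dot x_{i+1}=\dot x_i+\dot\Delta_i$ and
\[
\dot\Delta_{i+1}=(1+O(\Delta_0^3))\dot\Delta_i+O(\Delta_0^4)\dot x_i.
\]
Both $q\Delta_0^3$ and $q^2\Delta_0^4$ are $O(t^{-4})$, so induction gives $\dot x_q=q(1+o(1))>0$. This proves the assertions about loops.
\end{proof}

Consequently, the orbits with lengths in a compact subset of $(0,\infty)\setminus\ell\N$ have boundedly many reflections, locally uniformly in $\Omega$, and form a compact set. If $L\notin\ell\N$ and all orbits of length $L$ are nondegenerate, then they are finite in number and $L$ is isolated in $\LSP(\Omega)$.

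\subsection{The wave trace}
We use the following facts about \eqref{trace}; see \cite{GM,PS}, \cite[Theorem 1.1]{Z1} and, for the phase, \cite{KKV}. For a fixed polygon $\gamma$, each $B^\bullet_{\gamma,j}$ is a smooth function of finitely many derivatives of the boundary at the vertices, as long as $\gamma$ is nondegenerate. If $\gamma$ is primitive, has $q$ reflections and is not its own reversal, then
\begin{equation}\label{lead}
B^\Dir_{\gamma,0}=\omega_q\,\frac{L\,e^{i\pi\sgn\pa^2\LL/4}}{|\det(I-P_\gamma)|^{1/2}},\qquad B^\Neu_{\gamma,0}=(-1)^qB^\Dir_{\gamma,0},
\end{equation}
where $\omega_q\neq0$ depends only on $q$.

With orthonormal eigenfunctions $u_k$ and outward normal $\nu$, define on $\R\times\pa\Omega$
\[
Q^\Dir=\sum_k\frac{\sin t\lambda_k}{\lambda_k}|\pa_\nu u_k|^2,\qquad
Q^\Neu=\sum_k\frac{\sin t\lambda_k}{\lambda_k}\bigl(\lambda_k^2|u_k|^2-|\pa_su_k|^2\bigr).
\]
For a deformation with outward normal velocity $\phi$, Hadamard's formula \cite[Lemma 1]{HZ} is
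\begin{equation}\label{had}
\dot w^\bullet(t)=\frac t2\int_{\pa\Omega}Q^\bullet(t,X)\phi(X)\,ds.
\end{equation}
The next statement is the usual geometric optics parametrix, in the form we need.

\begin{prop}\label{optics}
Let $J\subset\pa\Omega$ be open and connected. Let $\zeta_X$, $X\in J$, be a smooth family of regular loops of lengths $\Psi(X)$, none of which is its own reversal. Let $\rho\in C_c^\infty((0,\infty)\setminus\ell\N)$. Suppose that every periodic orbit with length in $\supp\rho$, started at a vertex $X\in J$, is $\zeta_X$ or its reversal. Then for $\phi\in C_c^\infty(J)$,
\[
\iint\rho(t)e^{i\lambda t}Q^\bullet\phi\,ds\,dt=\lambda^{3/2}\int_Je^{i\lambda\Psi}A(X,\lambda)\phi\,ds+O(\lambda^{-\infty}),
\]
where $A\sim\sum_{k\geq0}A_k(X)\lambda^{-k}$ does not depend on $\phi$. The term $A_0$ is the product of a nonzero constant, $\rho(\Psi)$ and a positive function. The Taylor coefficients of $A_k$ at $X$ are smooth functions of finitely many derivatives of $\rho$ at $\Psi(X)$ and of the boundary at the vertices of $\zeta_X$.
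\end{prop}

\begin{proof}
$Q^\bullet$ is the diagonal of a kernel on $\R\times\pa\Omega\times\pa\Omega$, made from boundary values of derivatives of $\sin(t\sqrt{-\Delta})/\sqrt{-\Delta}$. By propagation of singularities, only periodic rays with a vertex in $\supp\phi$ contribute to the integral. They are transversal because $\supp\rho$ misses $\ell\N$. Microlocally near such rays, the kernel is a classical Fourier integral operator whose full symbol is determined by transport equations along the ray \cite{Ch,GM}, \cite[Section 2]{HZ}.

By regularity, the kernel is there conormal to $t=S(X,Y)$, where $S$ is the length of the nearby trajectory from $X$ to $Y$. Its localized Fourier transform in $t$ is therefore $e^{i\lambda S}$ times a classical symbol. The order is $3/2$, since the free Green's function has order $-1/2$ and two derivatives are taken. The principal part is $\rho(S)$ times a positive function and a constant Maslov factor. Now put $Y=X$. The reversed loops contribute equally, by symmetry of the kernel.
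\end{proof}

\subsection{Marked orbits}
\begin{defi}
A \textbf{marked orbit} is a periodic orbit $\gamma$ with at least six reflections, together with a vertex $X$, its \textbf{mark}, such that $\gamma$ visits $X$ only once, is not orthogonal to the boundary there, and is regular as a loop at $X$. Its signature $\varsigma(\gamma)$ is that of this loop.
\end{defi}

A marked orbit is primitive and is not its own reversal. By regularity, there is a nearby loop at each point $Y\in\R^2$ close to $X$. Its length $\Psi(Y)$, the \textbf{loop function}, does not depend on the boundary near $X$, and $\nabla\Psi(X)$ is a nonzero normal vector. Let $L$ be the length of $\gamma$. In coordinates $(x,y)$ centered at $X$ with $y=\Psi-L$, the boundary is a graph $y=f(x)$ with $f(0)=f'(0)=0$. We call $f$ the \textbf{profile}, and we call $\gamma$ \textbf{flat} if $f$ vanishes to infinite order at $0$.

\begin{rema}[Restoration]\label{restore}
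Let $\gamma$ be flat, and deform the boundary slightly away from $X$. Let $\tilde\Psi$ be the new loop function, and let $\tilde X=(\tilde x,\tilde y)$ be any point close to $X$ with $\tilde\Psi(\tilde X)=L$. The curve $\tilde\Psi=L+f(x-\tilde x)$ is $C^\infty$-close to the old boundary near $X$. Gluing it in with a fixed cutoff gives a flat orbit with mark $\tilde X$ and the same length, signature and number of reflections.
\end{rema}

\begin{defi}\label{adm}
Let $K\subset\pa\Omega$ be compact and countable. A finite or infinite sequence of flat marked orbits $\gamma_n$ is \textbf{$K$-admissible} if:
\begin{enumerate}
\item the marks are distinct and lie outside $K$, and no unmarked vertex of any $\gamma_n$ lies in the closure of the set of marks;
\item every neighborhood of $K$ contains $\pa\gamma_n$ for all but finitely many $n$.
\end{enumerate}
A \textbf{quartet} consists of four regular loops with the same number of links and with signatures $\varsigma,\varsigma-2,\varsigma-4,\varsigma-6$ for some $\varsigma$. An \textbf{octet} consists of a quartet with an even number of links and a quartet with an odd number.
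\end{defi}

\section{A heteroclinic cycle}\label{sec:cycle}

\subsection{The string construction}
\begin{lemm}\label{string}
A dense set of domains have a smooth caustic $\Gamma$ of positive curvature such that the induced circle map $g$ has rational rotation number with odd denominator $q_0$, and all periodic points of $g$ are hyperbolic.
\end{lemm}

\begin{proof}
Every $\Omega\in\DD$ has a smooth caustic $\Gamma$ of positive curvature with irrational rotation number \cite{La,KP}. Let $h$ be its support function. For $P$ outside $\Gamma$, let $A_1,A_2$ be the points where the tangent lines from $P$ touch $\Gamma$, with normal angles $\theta_1<\theta_2<\theta_1+\pi$. The string function is
\begin{equation}\label{sigma}
\sigma(P)=|PA_1|+|PA_2|-\operatorname{arc}(A_1A_2)
=\bigl(h(\theta_1)+h(\theta_2)\bigr)\tan\frac{\theta_2-\theta_1}2-\int_{\theta_1}^{\theta_2}h.
\end{equation}
Its gradient is the sum of the unit vectors from $A_1$ and $A_2$ towards $P$. So the tables with caustic $\Gamma$ are exactly those bounded by level curves $\sigma=\sigma_0$, and small changes of $(h,\sigma_0)$ give small deformations of $\Omega$. The map $g\colon\theta_1\mapsto\theta_2$ satisfies $g'=|PA_1|/|PA_2|$ and $\pa g/\pa\sigma_0>0$.

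The rotation number is continuous in $\sigma_0$, and strictly increasing where it is irrational \cite[Section 11.1]{KH}. A small change of $\sigma_0$ thus makes it rational with odd denominator $q_0$. Pick a periodic point $\theta_0$. Add to $h$ a small function supported near $\theta_0$ which has a simple zero at $\theta_0$ and integral zero on each side of it. By \eqref{sigma}, the periodic orbit persists as the same polygon. Exactly one point of tangency slides along its link, so the multiplier changes. We may therefore assume that this orbit is hyperbolic.

The rotation number is now locally constant in $\sigma_0$. Since $\pa g^{q_0}/\pa\sigma_0>0$, the equation for periodic points defines $\sigma_0$ locally as a function of $\theta$, and the nonhyperbolic points are its critical points. Sard's theorem finishes the proof.
\end{proof}

Take such a domain, and view $g$ as a map of the boundary. Choose adjacent periodic points $a_0$ and $b_0$, repelling and attracting respectively. Their orbits $(a_i)$ and $(b_i)$ are hyperbolic billiard orbits. The $g$-orbit of any point between $a_0$ and $b_0$ tends to $(a_i)$ in the past and to $(b_i)$ in the future.

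We recall three facts from Aubry--Mather theory \cite[Section 5]{Ba}, \cite[Section 1.3]{Si}. Orbits on an invariant circle are maximal, meaning that their finite segments maximize length. Neighboring periodic maximal orbits are joined by maximal heteroclinic orbits in both directions. For a given rational rotation number, the lifts of the periodic maximal orbits and of the maximal heteroclinic orbits in one direction form a strictly ordered set.

Each point between $a_0$ and $b_0$ lies on a heteroclinic maximal orbit, hence on no periodic one of this rotation number. So $(a_i)$ and $(b_i)$ are neighbors, and there is an orbit $(z_i)$ tending to $(b_i)$ in the past and to $(a_i)$ in the future. By the ordering, its vertices are distinct from each other and from all $a_i,b_i$. Choose $X_*$ between $a_0$ and $b_0$ whose $g$-orbit contains no $z_i$.

We may assume that $(z_i)$ has no nonzero bounded Jacobi field, by the following standard deformation (compare \cite{DOP}). The fields bounded in the past form a line, as do those bounded in the future. If the two lines coincide, choose a vertex where the common field is nonzero. Change the curvature there slightly, keeping the point and its tangent. This alters one diagonal entry of the Hessian and separates the lines. We take the support of this deformation disjoint from the other $z_i$ and from the closure of the orbit of $X_*$. Call the resulting domain $\Omega_1$. Such domains are dense in $\DD$.

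\subsection{Trajectories around the cycle}
For $X\in\R^2$ near $X_*$, let $g_1(X),g_2(X),\dots$ be the vertices of the ray leaving $X$ along its forward tangent to $\Gamma$, ignoring the boundary near $X_*$. Define $g_{-1}(X),g_{-2}(X),\dots$ by the backward tangent. The maps $g_i$ are uniformly Lipschitz. They approach $b_i$ as $i\to+\infty$ and $a_i$ as $i\to-\infty$, uniformly and exponentially fast. In particular, these rays miss the last deformation.

Choose coordinates $(x,y)$ centered at $X_*$ with $y=\sigma-\sigma_0$, so that $\pa\Omega_1$ is locally $y=0$. After rescaling $x$, the rectangle $D=\{|x|\leq1,\ |y|\leq y_0\}$ is as small as we wish.

\begin{lemm}\label{split}
If $D$ is small, there are $c,C_1>0$ and smooth functions $u,v$ on $D$ with $u+v=y$ such that the following holds for all large $n$. There is a smooth family of regular trajectories from $X\in D$ to $Y\in D$, with $q_0n$ links and length
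\[
S_n(X,Y)=s_n+u(X)+v(Y)+R_n(X,Y),
\]
where $C_1^{-1}\leq s_{n+1}-s_n\leq C_1$ and $\|R_n\|_{C^r}\leq C_re^{-cn}$ for every $r$. Their intermediate vertices lie outside $D$, and within $O(e^{-cn})$ of the set of points $g_i(X)$, $z_i$, $g_i(Y)$.
\end{lemm}

\begin{proof}
Write $n=n_1+n_2+n_3+n_4$ with $n_j=\lfloor(n+j-1)/4\rfloor$. Consider the approximate trajectory
\begin{equation}\label{pseudo}
X,\ g_1(X),\dots,g_{q_0n_1}(X),\ z_{1-q_0n_2},\dots,z_{q_0n_3},\ g_{1-q_0n_4}(Y),\dots,g_{-1}(Y),\ Y.
\end{equation}
The gradient of length in its intermediate vertices is $O(e^{-cn})$ in the maximum norm. Let $H_n$ be the Hessian when $X=Y=X_*$.

We claim that $H_n^{-1}$ exists and is bounded on $\ell^\infty$, uniformly for large $n$. Otherwise there are vectors $\xi^n$ of norm one with $H_n\xi^n\to0$ along a subsequence. Shift the indices so that a largest entry stays at a fixed place, and pass to a limit. We obtain a nonzero bounded Jacobi field of one of two kinds.

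It may be defined along all of $(a_i)$, $(b_i)$ or $(z_i)$. This is excluded by hyperbolicity and the choice of $\Omega_1$. Or it is defined along the forward or backward half of the orbit of $X_*$ and vanishes at $X_*$. But the bounded fields on such a half orbit form a line. That line is spanned by the derivative of $(X,g_{\pm1}(X),g_{\pm2}(X),\dots)$ along the boundary, which is nonzero at $X_*$. The claim follows.

Each component of the gradient involves three consecutive vertices, and the link lengths are bounded below. So all its derivatives are bounded in $\ell^\infty$, uniformly in $n$. The implicit function theorem gives, on a fixed $D\times D$, regular trajectories within $O(e^{-cn})$ of \eqref{pseudo}. Their derivatives in $(X,Y)$ of each order are bounded uniformly in $n$. The intermediate vertices miss $D$ if $D$ is small, because $X_*$ is not in the closure of the points $z_i$ and $g_i(X_*)$.

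Put $s_n=S_n(X_*,X_*)$. Passing from $n$ to $n+1$ inserts one turn near $(a_i)$ or $(b_i)$, which gives the bounds on $s_{n+1}-s_n$. Let $e^+(X)$ and $e^-(Y)$ be the unit directions of the first and last links of \eqref{pseudo}. The gradient of $S_n$ is given by the directions of the first and last links of the true trajectory. Hence it is bounded in each $C^r$, and
\[
\nabla_XS_n=-e^+(X)+O(e^{-cn}),\qquad\nabla_YS_n=e^-(Y)+O(e^{-cn}).
\]
As uniform limits of gradients, $-e^+=\nabla u$ and $e^-=\nabla v$, where $u(X_*)=v(X_*)=0$. Since $\nabla\sigma=e^--e^+$, we have $u+v=y$. Finally, $R_n$ is $O(e^{-cn})$ in $C^0$ and bounded in $C^{2r}$. Interpolation gives the $C^r$ estimate with $c/2$ in place of $c$.
\end{proof}

\section{Orbits of prescribed lengths}\label{sec:lengths}

\begin{prop}\label{lengths}
Given $U$ and $G$ as in Theorem \ref{prescribe}, there are $T_0$ and a compact countable set $K\subset\R^2$ with the following property. For every locally finite $\Lambda\subset[T_0,\infty)$ with $\NN_\Lambda\leq G$, some $\Omega\in U$ has $K\subset\pa\Omega$ and carries a $K$-admissible family consisting of one octet of length $L$ for each $L\in\Lambda$.
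\end{prop}

The proof takes up this section. We start from $\Omega_1\in U$ and change the boundary only in $D$. The half $x>0$ will carry the digits, and the half $x<0$ the marks.

\subsection{Scales and digits}
Let $E$ be the least concave majorant of $\sqrt{t(1+\log G(t))}$ on $[0,\infty)$. It is nondecreasing, and
\[
\sqrt t\leq E(t)=o(t),\qquad\log G(t)=o(E(t)),\qquad E(Ct)\leq CE(t)\quad(C\geq1).
\]
Set $t_1=1$, $J_k=E(t_k)$, $t_{k+1}=t_k+J_k$ and $\delta_k=e^{-J_k}$. Then $t_{k+1}/t_k\to1$, so $J_{k+1}/J_k\to1$. Also $t_k\gtrsim k^2$ and $J_k\gtrsim k$. Hence
\begin{equation}\label{scales}
M_k:=\lceil\delta_{k-1}/\delta_k\rceil=e^{o(J_k)},\qquad k=e^{o(J_k)},\qquad G(Ct_{k+1})=e^{o(J_k)}
\end{equation}
for each fixed $C$.

A \textbf{digit} of level $k$ is a pair $(j,\pm)$ with $j\in\Z$ and $|j|\leq M_k$. Assign to these digits disjoint intervals $[\xi-2w_k,\xi+2w_k]$ in $(\frac1{k+1},\frac1k)$, with $w_k=e^{-o(J_k)}$. Replace the boundary over each interval by the graph
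\begin{equation}\label{digit}
y=\delta_k\Bigl(j\pm\tfrac12(x-\xi)^2\Bigr)\chi\Bigl(\frac{x-\xi}{w_k}\Bigr),
\end{equation}
where $\chi\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. The $C^r$ norm of this function is $O(\delta_kM_kw_k^{-r})$, which tends to zero for every $r$. Doing this for all $k\geq k_0$, with $k_0$ large and fixed, gives a domain $\Omega_2\in U$.

Let $K$ consist of all $a_i,b_i,z_i$ and all the points $X$ and $g_i(X)$, where $X$ is either $X_*$ or the center $(\xi,j\delta_k)$ of a digit. The centers converge to $X_*$, so $K$ is a compact countable subset of $\pa\Omega_2$.

\subsection{Approximating one length}
Put $D_-=D\cap\{x\leq0\}$.

\begin{lemm}\label{tune}
There is $C_2$ such that for all large $N$ and all $T\geq C_2t_N$ there are eight smooth families of regular loops based at $X\in D_-$, forming an octet, whose lengths satisfy
\[
\|\Psi-T-y\|_{C^r(D_-)}\leq C_r\delta_N\qquad\text{for every }r.
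\]
Their intermediate vertices lie outside $D_-$ and within $O(e^{-cN})$ of $K\cup\{g_i(X)\}_{i\neq0}$. The constants do not depend on $N$ or $T$.
\end{lemm}

\begin{proof}
\emph{The itinerary.} Fix an integer $m_0\geq3+2(2C_1+1)/\delta_{k_0}$. The loop will visit $m=m_0+N-k_0$ digits. Their levels $k(1),\dots,k(m)$ are $k_0$, repeated $m_0$ times, followed by $k_0+1,\dots,N$. Set $k(m+1)=N$, and choose passage times
\[
n_i=\lceil3J_{k(i+1)}/c\rceil+N\quad(1\leq i\leq m),\qquad n_0\geq\lceil3J_N/c\rceil+N.
\]
For the least allowed $n_0$, we have $\sum s_{n_i}\lesssim\sum_{k\leq N}J_k+N^2\lesssim t_N$. This defines $C_2$. Increasing $n_0$, we can arrange that
\begin{equation}\label{coarse}
\Bigl|T-\sum_{i=0}^ms_{n_i}\Bigr|\leq2C_1,
\end{equation}
with either parity of $\sum n_i$. Since $q_0$ is odd, the number of links $q_0\sum n_i$ can have either parity.

\emph{The loop of a word.} Choose digits $(j_i,\pm_i)$ of these levels, located at $\xi_i$. For $|x_i-\xi_i|\leq w_{k(i)}$, let $X_i$ be the boundary point over $x_i$, and put $X_0=X_{m+1}=X$. Concatenate the trajectories of Lemma \ref{split}. Because $u+v=y$, the total length is
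\begin{equation}\label{Phi}
\Phi=\sum_{i=0}^ms_{n_i}+y(X)+\sum_{i=1}^m\delta_{k(i)}\Bigl(j_i\pm_i\tfrac12(x_i-\xi_i)^2\Bigr)+\sum_{i=0}^mR_{n_i}(X_i,X_{i+1}).
\end{equation}
The two remainders containing $x_i$ are $O(\delta_{k(i)}^3e^{-cN})$ in every $C^r$. Those containing $X$ are $O(\delta_N^3)$. After division by $\delta_{k(i)}$, the equation $\pa_{x_i}\Phi=0$ becomes
\[
x_i-\xi_i=O(\delta_{k(i)}^2e^{-cN}),
\]
where the right side depends on three consecutive points and obeys this bound in every $C^r$.

For large $N$, this system is a contraction of the box $|x_i-\xi_i|\leq w_{k(i)}$ in the maximum norm. So there is a unique critical point, and its derivatives in $X$ are bounded uniformly. It defines a loop whose vertices are located as claimed. Let $\Psi(X)$ be its length. Only the explicit dependence of \eqref{Phi} on $X$ contributes to $\nabla\Psi$, so
\begin{equation}\label{grad}
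\|\nabla(\Psi-y)\|_{C^r}\leq C_r\delta_N^3.
\end{equation}

The Hessian of $\Phi$ in $(x_1,\dots,x_m)$ is strictly diagonally dominant, so it is invertible with signature $\sum\pm_i1$. By taking a Schur complement, the loop is regular, and its signature is this sum plus the signatures of the $m+1$ pieces. The latter depend only on the $n_i$, since $D\times D$ is connected. Taking zero, one, two or three minus signs gives a quartet, whatever the $j_i$ are.

\emph{Choosing the digits.} Fix the $n_i$ and the signs. By \eqref{grad}, it remains to make the error $d=T-\Psi(X_*)$ at most $\delta_N$ in absolute value. Start with all $j_i=0$. Then $|d|\leq2C_1+1$ by \eqref{coarse} and \eqref{Phi}.

Suppose that we change a single $j_i$, of level $k$, from $0$ to $j$. Written in the displacements from the centers of the digits, $\Phi$ changes by $j\delta_k+O(\delta_k^3e^{-cN})$. Its critical value changes by an amount of the same form. To see this, interpolate linearly between the two functions. The contraction argument applies throughout, and the derivative of the critical value is the difference of the two functions at the critical point. With the best choice of $j$, the new error therefore satisfies
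\[
|d_{\mathrm{new}}|\leq\max\bigl(|d|-M_k\delta_k,\ \tfrac12\delta_k\bigr)+\tfrac14\delta_k.
\]
Do this for $i=1,\dots,m$ in turn. Each of the first $m_0$ steps either reduces $|d|$ by at least $\delta_{k_0}/2$ or leaves it at most $\delta_{k_0}$. So after them $|d|\leq\delta_{k_0}$. Since $M_k\delta_k\geq\delta_{k-1}$, each later step improves $|d|\leq\delta_{k-1}$ to $|d|\leq\delta_k$.
\end{proof}

\subsection{Attaining all lengths exactly}
Take $T_0=C_2t_{N_0}$ with $N_0$ large. For $N\geq N_0$ put $t^*=C_2t_{N+1}$. Divide $\Lambda\cap[C_2t_N,t^*)$ into at most $G(t^*)$ clusters of diameter at most $e^{-t^*}$. Let $Z$ be one of them, and put $T=\min Z$.

We first build a smooth staircase $\psi$ on $[0,1]$ which, for each $L\in Z$, equals $L-T$ on an open subinterval of $(\frac14,\frac34)$. For a gap $d$ between consecutive points of $Z$, use a rescaled copy of a fixed smooth step, of height $d$ and width $e^{-E(\log(1/d))}$. Gaps in $(e^{-n-1},e^{-n}]$ occur only for $n+1\geq t^*$. There are at most $G(n+1)$ of them, because their left endpoints are more than $e^{-n-1}$ apart. So the total width of the steps is at most
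\[
\sum_{n\geq t^*-1}G(n+1)e^{-E(n)}<\tfrac14
\]
for large $N$, which leaves room for the plateaus. Since $E(t)=o(t)$, a step has $C^r$ norm $O(d^{1/2})$. Thus $\|\psi\|_{C^r}=O(e^{-t^*/2})=O(\delta_N)$.

Next divide $(-\frac1N,-\frac1{N+1})$ into equal intervals, eight for each cluster. By \eqref{scales}, their width is $w=e^{-o(J_N)}$. Match the eight intervals of $Z$ with the eight loop functions $\Psi$ which Lemma \ref{tune} provides for $T$. On such an interval $(x_0,x_0+w)$, solve
\[
\Psi(x,y)=T+\psi\Bigl(\frac{x-x_0}{w}\Bigr)
\]
for $y$ as a function of $x$. Multiply the solution by a cutoff supported in the interval and equal to $1$ on its middle half, and take the graph as the new boundary. Its $C^r$ norm is $O(\delta_Nw^{-r})$, which tends to zero as $N\to\infty$ for every $r$. The supports are disjoint. So for large $N_0$, all these changes together give a domain $\Omega\in U$. The estimates depend on $\Lambda$ only through $G$.

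On the plateau belonging to $L$, the boundary is the level curve $\Psi=L$. The loop at any interior point of the plateau is therefore a flat marked orbit of length $L$. It is not orthogonal at the mark, because its first and last links are close to the two tangents from $X_*$ to $\Gamma$. Choose one orbit on each plateau. The marks are distinct, lie in $D_-\setminus K$, and can accumulate only at $X_*$. Both conditions of Definition \ref{adm} now follow from the last part of Lemma \ref{tune} and the uniform continuity of the $g_i$. This proves Proposition \ref{lengths}. \qed

\section{Removing stray orbits}\label{sec:stray}

\subsection{Orbits with a free vertex}
\begin{lemm}\label{sard}
Let $V\subsetneq\pa\Omega$ be closed and let $\Lambda'\subset(0,\infty)$ be countable. There are arbitrarily small deformations of $\Omega$, vanishing to infinite order on $V$, after which $\ell\N\cap\Lambda'=\emptyset$ and every periodic orbit with length in $\Lambda'$ has all its vertices in $V$.
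\end{lemm}

\begin{proof}
Take a smooth $\phi\geq0$ which vanishes exactly on $V$, to infinite order. Consider the boundaries $X+\tau\phi(X)\nu(X)$ for small $\tau$. The perimeter increases strictly with $\tau$, so the first requirement excludes countably many $\tau$.

At a periodic orbit with a vertex outside $V$, we have $\pa_\tau\LL>0$, since the gradient of length at each vertex is a positive multiple of the outward normal. Fix $q$ and $L\in\Lambda'$. In the space of pairs consisting of $\tau$ and a $q$-gon, the set $\{\LL=L,\ \pa_\tau\LL>0\}$ is a hypersurface. The orbits in it are the critical points of the function $\tau$. By Sard's theorem, they occur only for a null set of $\tau$. Take the union over $q$ and $L$.
\end{proof}

\subsection{General position}
\begin{prop}\label{gp}
Given a $K$-admissible family on $\Omega$, there are arbitrarily close domains carrying a $K$-admissible family $(\gamma_n)$ with the same lengths, signatures and numbers of reflections, and with two further properties. The sets $K,\pa\gamma_1,\pa\gamma_2,\dots$ are disjoint. Every periodic orbit with vertices in their union $V$ either has all its vertices in $K$, or is some $\gamma_n$ or one of its iterates.
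\end{prop}

\begin{proof}
We treat the orbits in order. At stage $n$, let $F=K\cup\pa\gamma_1\cup\dots\cup\pa\gamma_{n-1}$. We shall not change the boundary near $F$. Write $\gamma=\gamma_n$, with mark $X$ and length $L$.

\emph{A family of deformations.} Let $P_1,\dots,P_s$ be the distinct unmarked vertices of $\gamma$ outside $F$. Near each $P_i$, write the boundary as a graph and add an affine function times a cutoff. Choose the supports disjoint from each other, from $F$ and from the closure of the set of marks. This gives parameters $\tau\in\R^{2s}$ and loop functions $\Psi_\tau$. Near $(0,X)$, the set
\[
M=\{(\tau,Y):\Psi_\tau(Y)=L\}
\]
is a connected manifold of dimension $2s+1$.

Each point of $M$ close to $(0,X)$ yields an admissible family on a nearby domain. Indeed, only finitely many orbits meet the supports. We restore each of them by Remark \ref{restore}, using the mark $Y$ for $\gamma$. The restorations do not interfere, since each mark is an isolated point of $K\cup\bigcup_m\pa\gamma_m$.

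If points of $M$ arbitrarily close to $(0,X)$ increase $s$, pass to one of them and start again. This can happen only finitely often, so assume that it does not happen. Then the vertices coinciding at $P_i$ continue to coincide on $M$. The vertices in $F$ stay in $F$, and so do not move, because $F$ is countable.

We obtain a smooth map $(\tau,Y)\mapsto(P_1,\dots,P_s,Y)$. It takes $M$ into the hypersurface $\Sigma\subset\R^{2s+2}$ on which the polygon with this pattern of vertices has perimeter $L$. The map has a smooth left inverse: the polygon determines the tangent at $P_i$ by the reflection law, and the point and tangent determine the affine function. Its image is therefore open in $\Sigma$. Note that $\Sigma$ projects openly to the variables $(P_i)$, and that for fixed $(P_i)$ the point $Y$ ranges over an arc of an ellipse. Thus, on the image, the $P_i$ satisfy no nontrivial real algebraic relation, and $Y$ is not confined to a line determined by the $P_i$.

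\emph{The vertices are distinct and lie outside $F$.} Identify $\R^2$ with $\C$. The reflection law at a vertex $v$ with neighbors $p,p'$ implies
\begin{equation}\label{refl}
(p-v)(p'-v)\,\nu(v)^{-2}\in\R.
\end{equation}
If $\gamma$ has a vertex in $F$, it has one, say $v$, with a neighbor outside $F$. Both $v$ and $\nu(v)$ are fixed on $M$. If one of the neighbors is $Y$, then \eqref{refl} confines $Y$ to a line. Otherwise it is a nontrivial relation among the $P_i$. Both are impossible.

Suppose next that $\gamma$ visits $v=P_i$ twice, with neighbors $p,p'$ and $r,r'$. These unordered pairs differ, since $\gamma$ is primitive and is not its own reversal. By \eqref{refl},
\begin{equation}\label{ratio}
\frac{(p-v)(p'-v)}{(r-v)(r'-v)}\in\R.
\end{equation}
The left side is a nonconstant rational function of $v$. If $Y$ does not occur in it, \eqref{ratio} is a nontrivial relation among the $P_i$. Otherwise $Y$ occurs exactly once, because its two neighbors are distinct, and \eqref{ratio} confines it to a line. Again both are impossible.

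\emph{A generic polygon.} It follows that $M$ parametrizes all polygons near $\gamma$ of perimeter $L$. Take a vertex $v$ of $\gamma$ with neighbors $p,p'$, and a different unordered pair $r,r'$ in $(F\cup\pa\gamma)\setminus\{v\}$, allowing $r=r'$. The relation \eqref{ratio} is nontrivial and involves at most five vertices of $\gamma$. A sixth vertex can be used to solve the perimeter constraint, so the relation defines a null set in $\Sigma$. There are countably many such relations. Pass to a point of $M$ close to $(0,X)$ where all of them fail.

Now any periodic orbit with vertices in $F\cup\pa\gamma$ which passes through a vertex of $\gamma$ has the same neighbors there as $\gamma$. Hence it is $\gamma$ or an iterate. This completes stage $n$.

Make the stages so small that the domains converge and that stage $n$ moves the vertices of each $\gamma_m$ by less than $2^{-n}/m$. Later stages change neither $\gamma_n$ nor the jets at its vertices. The limit family is therefore admissible. Given an orbit with vertices in $V$ but not all in $K$, apply the conclusion of stage $n$, where $n$ is the largest index for which the orbit meets $\pa\gamma_n$.
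\end{proof}

\section{Proof of Theorem \ref{prescribe}}\label{sec:proof}

\subsection{The invariants of a nearly flat orbit}
\begin{lemm}\label{inv}
Let $\gamma$ be a flat marked orbit with $q$ reflections, such that the only periodic orbits with vertices in $\pa\gamma$ are $\gamma$ and its iterates. Change the Taylor series of its profile to
\begin{equation}\label{profile}
\eps\Bigl(\frac{x^2}2+\sum_{j\geq1}c_jx^{2j+2}\Bigr),\qquad0<\eps\leq\eps_0,\quad c_j\in\R,
\end{equation}
where $\eps_0$ is small. Then $\det(I-P_\gamma)$ is a nonzero constant times $\eps$, and
\begin{align}
B^\Dir_{\gamma,0}&=C_\gamma\,\omega_q\,e^{i\pi(\varsigma(\gamma)+1)/4}\eps^{-1/2},\qquad C_\gamma>0,\label{B0}\\
B^\bullet_{\gamma,j}&=B^\bullet_{\gamma,0}\,\eps^{-j}\bigl(i^{j+2}(2j+1)!!\,c_j+\mathcal R_j^\bullet(\eps,c_1,\dots,c_{j-1})\bigr),\qquad j\geq1.\label{Bj}
\end{align}
The remainder $\mathcal R_j^\bullet$ is bounded uniformly in $\eps$ when $c_1,\dots,c_{j-1}$ are bounded.
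\end{lemm}

\begin{proof}
Eliminating the unmarked vertices reduces $\LL$ to $L+f(x)$, where $f$ is the profile. So $\det\pa^2\LL$ is a nonzero constant times $\eps$, and $\sgn\pa^2\LL=\varsigma(\gamma)+1$. With \eqref{lead}, this proves the first two assertions.

The invariants depend only on jets, so we may compute them in any domain with the given jets. By Borel's lemma and Lemma \ref{sard} with $V=\pa\gamma$, we can choose one in which $L\notin\ell\N$ and $\gamma$ is the only orbit of length $L$. Vary the profile near the mark to $f+\tau\dot f$, where $\dot f=O(x^2)$. For small $\tau$, the orbit $\gamma$ remains the only one with length near $L$. Formula \eqref{had} and Proposition \ref{optics} give
\begin{equation}\label{var}
\sum_j\pa_\tau B^\bullet_{\gamma,j}\,\lambda^{-j}\sim\lambda^{3/2}\int e^{i\lambda f(x)}\dot f(x)A(x,\lambda)\,dx.
\end{equation}
The right side is expanded by stationary phase at $0$, and $A\sim\sum A_k\lambda^{-k}$ has absorbed the factor $t/2$ and a Jacobian. The loop at the mark is regular whatever the profile is. So the Taylor coefficients of $A_k$ are smooth in those of $f$, even at $f''(0)=0$.

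Here is why the expansion \eqref{trace} may be differentiated in $\tau$. For each $\tau$, the derivative of its left side has the expansion supplied by Proposition \ref{optics}, with coefficients continuous in $\tau$. Fix an order of truncation. The set of $\tau$ where the remainder estimate holds with a given constant is closed. By Baire's theorem, the estimate is locally uniform on a dense open set. Integrating in $\tau$ identifies the coefficients there, and continuity identifies them everywhere.

Put $\alpha=A_0(0)e^{i\pi/4}(2\pi/\eps)^{1/2}$. If $\dot f=x^{2j+2}$ near $0$, the right side of \eqref{var} begins with
\[
\alpha\,(2j+1)!!\,(i/\eps)^{j+1}\lambda^{-j}.
\]
For $j=0$ we have $\pa_\tau\eps=2$, so $\pa_\tau B^\bullet_{\gamma,0}=-B^\bullet_{\gamma,0}/\eps$ and $\alpha=iB^\bullet_{\gamma,0}$. For $j\geq1$ we conclude that $c_j$ does not affect the invariants of index less than $j$, and enters $B^\bullet_{\gamma,j}$ as in \eqref{Bj}.

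To bound $\mathcal R^\bullet_j$, set $c_k=0$ for $k\geq j$ and write \eqref{profile} as $\eps P(x)$. With $\dot f=\eps P$, formula \eqref{var} computes $\eps\pa_\eps B^\bullet_{\gamma,j}$. Stationary phase in the parameter $\lambda\eps$ gives terms
\[
O(1)\,\eps\,\lambda^{3/2-k}(\lambda\eps)^{-n-1/2},\qquad k,n\geq0.
\]
Those of order $\lambda^{-j}$ have $n\leq j+1$. Hence $\eps\pa_\eps B^\bullet_{\gamma,j}=O(\eps^{-j-1/2})$. Integration from $\eps_0$ gives $B^\bullet_{\gamma,j}=O(\eps^{-j-1/2})$, as required.
\end{proof}

\subsection{Matching the invariants at one length}
\begin{lemm}\label{match}
Take an octet from a family as in Proposition \ref{gp}, and any numbers $\beta_j^\bullet\in\C$. There are arbitrarily small deformations, supported near the eight marks and fixing them and their tangents, after which the eight orbits and all their iterates are nondegenerate and
\[
\sum_{\gamma\text{ in the octet}}B^\bullet_{\gamma,j}=\beta_j^\bullet\qquad(j\geq0,\ \bullet=\Dir,\Neu).
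\]
\end{lemm}

\begin{proof}
Give each orbit a profile \eqref{profile} with its own parameters. By \eqref{lead}, the equations for $j=0$ prescribe the sum of the $B^\Dir_{\gamma,0}$ over each quartet. It must be $(\beta_0^\Dir+\beta_0^\Neu)/2$ for the even one and $(\beta_0^\Dir-\beta_0^\Neu)/2$ for the odd one.

Number the orbits of a quartet by $k=0,1,2,3$, so that their signatures are $\varsigma-2k$. By \eqref{B0}, their leading invariants are $\omega(-i)^kr_k$, where $|\omega|=1$ and $r_k$ is a positive constant times $\eps_k^{-1/2}$. The sum is
\[
\omega\bigl((r_0-r_2)-i(r_1-r_3)\bigr).
\]
In both quartets take $r_2=r_3=R$, with $R$ large, and solve for $r_0$ and $r_1$. They differ from $R$ by constants, so every $\eps_k\asymp R^{-2}$. The trace of each $P_\gamma$ is a nonconstant affine function of its $\eps$. Excluding countably many $R$, we ensure that no eigenvalue of any $P_\gamma$ is a root of unity.

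For $j\geq1$, set $c_j=0$ on the orbits numbered $2$ and $3$. Suppose that the coefficients of index less than $j$ have been chosen and stay bounded as $R\to\infty$. Add and subtract the two equations of order $j$, and use \eqref{Bj}. For each quartet we get one equation
\[
r_0\eps_0^{-j}c_j^{(0)}-i\,r_1\eps_1^{-j}c_j^{(1)}=O(R^{2j+1}),
\]
where the indices $0,1$ refer to the orbits and the right side is already determined. It has a unique real solution, which is bounded as $R\to\infty$. This defines all the coefficients.

Given $r$, realize the terms of \eqref{profile} of degree at most $r$ using a fixed cutoff. This deformation is $O(R^{-2})$ in $C^r$. Fix a large $R$. By Borel's lemma, the remaining terms can be realized by a function of arbitrarily small support and $C^r$ norm. As $r$ is arbitrary, the deformation can be made arbitrarily small in $C^\infty$.
\end{proof}

\subsection{Conclusion}
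Choose a nonempty open set $U'$ and $\kappa_0\in(1,2]$ with $\kappa U'\subset U$ for $1\leq\kappa\leq\kappa_0$. Apply Proposition \ref{lengths} to $U'$ and $G(2t)$, obtaining $T_0'$ and $K'$. Put $T_0=2T_0'$, and let $\Lambda$, $\Lambda'$ and $\beta^\bullet_j(L)$ be given.

There are countably many closed polygons with vertices in $K'$. So we can choose $\kappa\in[1,\kappa_0]$ such that no closed polygon with vertices in $K=\kappa K'$ has perimeter in $\Lambda'$. We have $\NN_{\Lambda/\kappa}(t)\leq G(2t)$. Use Proposition \ref{lengths} for $\Lambda/\kappa$, dilate by $\kappa$, and apply Proposition \ref{gp}. The result is a domain in $U$ with an octet of each length $L\in\Lambda$. Among the orbits with vertices in the closed countable set $V$, only the $\gamma_n$ and their iterates can have length in $\Lambda'$. This property depends only on $V$ and the tangents along it.

Go through $\Lambda$ in increasing order. At $L$, finitely many iterates of earlier orbits have length $L$. They are nondegenerate and their invariants are already fixed. Subtract these invariants from $\beta^\bullet_j(L)$, and apply Lemma \ref{match} to the octet of length $L$, with supports containing no other point of $V$. Take the deformations so small that they converge in $U$.

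Finally, apply Lemma \ref{sard} to $V$ and $\Lambda'$. It changes no jets on $V$, and so no invariants of the chosen orbits. Afterwards $\Lambda'\cap\ell\N=\emptyset$, and the only orbits with lengths in $\Lambda'$ are the $\gamma_n$ and their iterates. All three assertions of Theorem \ref{prescribe} follow. \qed

\section{Proof of Theorem \ref{converse}}\label{sec:conv}

\subsection{Orbits with many reflections}
\begin{lemm}\label{audible}
Let $\Omega\in\DD$ and let $t$ be large. Every silent length in $(0,t]\setminus\ell\N$ is the length of an orbit with at most $t^4$ reflections.
\end{lemm}

\begin{proof}
Suppose that $L$ is a counterexample. By Lemma \ref{glancing}, all orbits of length $L$ belong to a single family of regular loops on $J=\pa\Omega$. Its length function $\Psi$ has $L$ as a critical value. Choose $\rho\geq0$ equal to $1$ near $L$, with small support. Then $\rho w^\Dir_\Omega$ is smooth, and by compactness the hypothesis of Proposition \ref{optics} holds.

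Dilate $\Omega$ about an interior point. The normal velocity is $\phi=X\cdot\nu>0$, and the variation of the wave trace is $-t\,\pa_tw^\Dir_\Omega$, which is smooth near $L$. By \eqref{had} and Proposition \ref{optics},
\[
\int_{\pa\Omega}e^{i\lambda\Psi}|A_0|\,\phi\,ds=O(|\lambda|^{-1}).
\]
The left side is the Fourier transform of the positive measure $\mu=\Psi_*(|A_0|\phi\,ds)$. It lies in $L^{4/3}$, so $\mu$ has a density in $L^4$. Thus $\mu([L-\delta,L+\delta])=O(\delta^{3/4})$. But $|\Psi-L|\leq\delta$ on an arc of length comparable to $\delta^{1/2}$ around a critical point, so $\mu([L-\delta,L+\delta])\gtrsim\delta^{1/2}$. This is a contradiction.
\end{proof}

\subsection{Orbits with few reflections}
We use Yomdin's theorem \cite{Yo}, \cite[Chapter 9]{YC} in the following form. Suppose that the derivatives of order $r$ of a function on a planar disk of radius $\varrho$ are bounded by $M$. Then its critical values can be covered by
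\begin{equation}\label{yomdin}
C_r\bigl(1+(M\varrho^r/\delta)^{2/r}\bigr)
\end{equation}
intervals of length $\delta$.

Let $\theta$ be the direction of the tangent at a boundary point, and let $\varphi\in(0,\pi)$ be its angle with the outgoing ray. The billiard map $\BB$ extends smoothly to $0\leq\varphi\leq\pi$, depends continuously on $\Omega$, and satisfies $\varphi'=\varphi+O(\sin^2\varphi)$. With $v=\log\tan(\varphi/2)$, it therefore has the form
\[
\theta'=\theta+\varphi+\varphi',\qquad v'=v+H(\theta,\varphi)\sin\varphi,
\]
where $H$ is smooth on the closed annulus and vanishes for the disk.

Fix a small $\eps>0$. Take $\Omega$ so close to the unit disk that $\|H\|_{C^1}\leq\eps^2$ and every chord has length at least $\sin\varphi$. Since $\pa_v=\sin\varphi\,\pa_\varphi$, in the coordinates $(\eps\theta,v)$ we have
\begin{equation}\label{DB}
\|D\BB\|\leq1+C_0\eps\sin\varphi,\qquad\|D^r\BB\|\leq C_r\sin\varphi\quad(r\geq2).
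\end{equation}
Here $C_0$ is absolute, while $C_r$ may depend on $\eps$ and $\Omega$.

Consider a periodic orbit of length at most $t$ with $q\leq t^4$ reflections. Then $\sum\sin\varphi_i\leq t$. The exterior angles of a closed polygon add up to at least $2\pi$. So we may start the orbit at a point where $\sin\varphi\geq2/q$, and hence $|v|=O(\log t)$.

Put $\varrho=e^{-3C_0\eps t}$. A change of $v$ by at most $1$ changes $\sin\varphi$ by a factor less than $3$. By induction and \eqref{DB}, the first $q$ images of the disk of radius $\varrho$ about the starting point stay within distance $1$ of the orbit. Along the trajectories from this disk, $\sum\sin\varphi_i\leq3t$. Let $\Pi_k=\prod_{i<k}(1+C_0\eps\sin\varphi_i)\leq\varrho^{-1}$. We claim that
\begin{equation}\label{iter}
\|D^r\BB^k\|\leq C_r\,t^{r-1}\Pi_k^r\qquad(k\leq q)
\end{equation}
on the disk. For $r=1$ this is \eqref{DB}. For $r\geq2$, the chain rule and the bounds of lower order give
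\[
\|D^r\BB^{k+1}\|\leq(1+C_0\eps\sin\varphi_k)\|D^r\BB^k\|+C_r\,t^{r-2}\Pi_k^r\sin\varphi_k.
\]
Dividing by $\Pi_{k+1}^r$ and summing proves the claim.

For a point of the disk, lift the arclength coordinates of its trajectory so that $0<s_{i+1}-s_i<\ell$. Let $\ell_i$ be the lengths of the links. For $1\leq p<q$, put
\[
F_{p,q}=\sum_{i<q}\ell_i-(s_q-s_0-p\ell)\cos\varphi_0.
\]
The first variation of length gives
\[
dF_{p,q}=(\cos\varphi_q-\cos\varphi_0)\,ds_q-(s_q-s_0-p\ell)\,d\cos\varphi_0.
\]
So the length of any periodic orbit of type $(p,q)$ starting in the disk is a critical value of $F_{p,q}$. By \eqref{iter}, $\|D^rF_{p,q}\|\leq C_rt^{r+4}\varrho^{-r}$.

There are at most $t^8$ pairs $(p,q)$. For each of them, $O(\varrho^{-2}\log t)$ such disks cover all the starting points. Apply \eqref{yomdin} with $\delta=e^{-t}$, and add the $O(t)$ multiples of $\ell$. By Lemma \ref{audible},
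\[
\NN_{\Sil(\Omega)}(t)\leq C_r\,t^{C}\,e^{6C_0\eps t+2t/r}
\]
for large $t$. Since $r$ is arbitrary, $\ent\Sil(\Omega)\leq6C_0\eps$. Taking $\eps\leq\eta/6C_0$ proves Theorem \ref{converse}. \qed

\end{document}
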